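# Non-vanishing of Dirichlet L-functions beyond one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $L(\frac12,\chi)\neq0$ for at least $\frac59-o(1)$ of the even primitive Dirichlet characters of conductor at most $Q$. The best previous proportions were $\frac12$ unconditionally and $0.51118$ under the Generalised Riemann Hypothesis (GRH). Under GRH we obtain $\frac9{16}$, by extending the support in the one-level density to $(-\frac{16}7,\frac{16}7)$.

## 1. Introduction

It is conjectured that $L(\frac12,\chi)\ne0$ for every primitive character $\chi$. For a single large modulus, Iwaniec and Sarnak [IS] proved this for a proportion $\frac13$ of the characters. Khan, Milićević and Ngo [KMN] obtained $\frac5{13}$ for prime moduli. Durkan and Pearce-Crump [DP] obtained $\frac38$ for all admissible moduli, $\frac5{13}$ for almost all, and $\frac25$ for a special family.

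On average over the modulus the known proportion is $\frac12$. This was announced in [IS] and follows from a theorem of Conrey, Iwaniec and Soundararajan [CIS]. Passing $\frac12$ unconditionally has remained open. Pratt [P] published the proportion $0.50073$, but Čech and Matomäki [CM] report a crucial error in the calculation and prove that its class of mollifiers cannot pass $\frac12$.

Under GRH the record is $\frac12+\frac{25}{2236}=0.51118\ldots$, due to Drappeau, Pratt and Radziwiłł [DPR]. It comes from their unconditional one-level density theorem with support $2+\frac{50}{1093}$.

**Theorem 1.** As $Q\to\infty$, at least $\frac59-o(1)$ of the even primitive characters of conductor at most $Q$ satisfy $L(\frac12,\chi)\neq0$.

Evenness is used only when we quote the mean value theorem of [CIS]. Its authors state that odd characters can be treated in the same way, but write out only the even case. Everything proved here covers both parities, so the odd form of their theorem gives $\frac59$ for all primitive characters.

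Fix a parity and a smooth function $W\ge0$, $W\not\equiv0$, supported in $[1,2]$. Let $\langle\,\cdot\,\rangle$ be the average over primitive characters of that parity, where characters modulo $q$ have weight $W(q/Q)$. The total weight is $\asymp Q^2$. Writing the non-trivial zeros of $L(s,\chi)$ as $\frac12+i\gamma$, put
$$\mathcal D(\chi,\phi)=\sum_\gamma\phi\Big(\frac{\gamma\log Q}{2\pi}\Big).$$

**Theorem 2.** Assume GRH for Dirichlet $L$-functions. If $\phi$ is an even Schwartz function with $\operatorname{supp}\hat\phi\subset(-\frac{16}7,\frac{16}7)$, then $\langle\mathcal D(\chi,\phi)\rangle\to\hat\phi(0)$. Consequently at least $\frac9{16}-o(1)$ of the primitive characters of either parity and conductor at most $Q$ satisfy $L(\frac12,\chi)\ne0$.

**Method.** The starting point is Lau's treatment [L] of $\sum d_k(n)d(n+h)$. He glues variables into one factor $r$ of moderate size and applies Cauchy–Schwarz in the rest. Following Grimmelt and Merikoski [GM1], he then reads the off-diagonal as a determinant equation with a weight on $\mathbb P^1(\mathbb Z/r_1)\times\mathbb P^1(\mathbb Z/r_2)$.

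Proposition 3 carries this idea over to primitive characters. It is a dispersion estimate in the tradition of [F, BFI]. Its proof uses the mean square of a Poincaré series, in the spirit of [DFI, GM2], and loses nothing to exceptional eigenvalues.

In the complementary range, Poisson summation produces powers of Gauss sums. Proposition 6 obtains cancellation in these from one small prime factor of the modulus. Factorable moduli were used for a related purpose by Radziwiłł and Yang [RY].

Together these estimates allow the unbalanced two-piece mollifier of [MV, KMN] with lengths nearly $Q^{3/4}$ and $Q^{1/2}$.

## 2. Notation and standard facts

We write $X\lesssim Y$ if $X\ll_\kappa Q^\kappa Y$ for every $\kappa>0$. A star restricts a sum to primitive characters or reduced residues. We write $\tau$ for the divisor function, $c_q$ for the Ramanujan sum, and $\mathfrak g(\chi)=q^{-1/2}\sum_{a\bmod q}\chi(a)e(a/q)$. For a finite sequence $\alpha$ with $\ell^2$-norm $\|\alpha\|$, put
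$$\alpha[\chi]=\sum_n\alpha_n\chi(n),\qquad S_\alpha(x)=\sum_n\alpha_ne(nx).$$

The following facts are standard; see [IK]. Reduced fractions $a/k$ with $d\mid k$ and $k\le K$ are $d/K^2$-spaced. So for $\alpha$ supported on $|n|\le N$, with $N\geq1$, the large sieve gives
$$\sum_{k\le K,\ d\mid k}\ \sum_{a\bmod k}^*|S_\alpha(a/k)|^2\ll(K^2/d+N)\|\alpha\|^2.\tag{2.1}$$
For any function $f$ on $\mathbb Z/k$,
$$\sum^*_{\chi\bmod k}\Big|\sum_nf(n)\chi(n)\Big|^2\le\sum^*_{a\bmod k}\Big|\sum_nf(n)e(an/k)\Big|^2.\tag{2.2}$$
For $m\ne n$,
$$\sum_{q\le X}\Big|\sum^*_{\chi\bmod q}\chi(m)\bar\chi(n)\Big|+\sum_{q\le X}|c_q(m-n)|\ll X\tau(|m-n|).\tag{2.3}$$
We also use Weil's bound $|S(m,n;k)|\le\tau(k)(m,n,k)^{1/2}k^{1/2}$ for Kloosterman sums.

A *polynomial of length $X$* is a sum $A(\chi)=\sum_{1\le n\le X}a_n\chi(n)$ with $a_n\lesssim n^{-1/2}$ independent of $\chi$ and $q$. If $\omega$ is a bounded function of the modulus and $X\le Q^{O(1)}$, then (2.3) gives
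$$\langle\omega A\rangle-a_1\langle\omega\rangle\lesssim X^{1/2}/Q.\tag{2.4}$$

## 3. A bilinear estimate

Fix $0<\varepsilon<\frac1{20}$ and suppose that
$$1\le M\le Q^{2-\varepsilon},\qquad1\le R\le Q^{2/3-\varepsilon},\qquad MR^4\le Q^{4-\varepsilon}.\tag{3.1}$$
Let $\alpha$ be supported on $|m|\le M$, with $\|\alpha\|\le1$. Let $\beta$ be supported on $R<r\le2R$, with $|\beta_r|\le1$.

**Proposition 3.** Let $\delta=\varepsilon/3000$. For every positive integer $\ell\le Q^\delta$,
$$\sum_{\ell\mid q}W(q/Q)\sum^*_{\chi\bmod q}\alpha[\chi]\beta[\chi]\ll Q^{2-\delta}R^{1/2}.$$

We first prove a version with Ramanujan sums. Put $F(a,q)=\sum_{(r,q)=1}\beta_re(-a\bar r/q)$ and
$$E(q)=\sum_m\sum_{(r,q)=1}\alpha_m\beta_rc_q(mr-1)=\sum^*_{a\bmod q}S_\alpha(a/q)F(a,q).$$
Orthogonality and (2.1) give
$$\sum_{a\bmod q}|F(a,q)|^2\ll(q+R)R,\qquad\sum_{q\le2Q}|E(q)|\ll Q^2R^{1/2}.\tag{3.2}$$

**Lemma 4.** For $D\le Q$,
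$$\Sigma:=\sum_{D\mid q}W(q/Q)E(q)\lesssim DQ^{2-\varepsilon/80}R^{1/2}.$$

*Proof.* Set
$$T=Q^{\varepsilon/10},\quad\Delta=T^{-1/8},\quad C=RT,\quad Z=\frac Q{4C},\quad H_0=T\max\Big(1,\frac{R^4T^2}{Q^2}\Big).$$
By (3.1), $Z^2/H_0\gg T$. Let $J=\lceil Z^2/H_0\rceil$, $H=Z^2/J\asymp H_0$ and $Y=JH^2$. Then
$$H,J\gg T,\qquad MH/Q^2\ll T^{-1},\qquad Y\gg R^2,\qquad C^2JH=Q^2/16.\tag{3.3}$$

**Step 1: cells and Cauchy–Schwarz.** Let $G=\mathrm{SL}_2(\mathbb R)$, and let $\mathcal V$ be the set of primitive integer column vectors $x=(a,q)$ with $D\mid q$. For $0\le j<J$ define the trapezoid
$$B_j=\{(\sigma t,t):Z\le t<(1+\Delta)Z,\ j/J\le\sigma<(j+1)/J\}.$$
For every $g\in G$,
$$|\mathcal V\cap gB_j|\ll H.\tag{3.4}$$
Indeed, $gB_j$ lies in a triangle of area $O(H)$ with a vertex at the origin. Primitive vectors in it that are consecutive by direction span non-overlapping triangles of area at least $\frac12$.

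Use the coordinates
$$g=n(u)\begin{pmatrix}1/y&0\\c&y\end{pmatrix},\qquad n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},$$
in which Haar measure is $dg=du\,dc\,dy$. The equation $g(\sigma t,t)=(a,q)$ means
$$q=t(y+c\sigma),\qquad\frac aq=u+\frac\sigma{y(y+c\sigma)}.\tag{3.5}$$
Let $\mathcal R=[0,C]\times[C,8C]$, and let $\Omega$ be the set of $g$ with $0\le u<1$ and $(c,y)\in\mathcal R$. If $(c,y)\in\mathcal R$, then on $gB_j$:

- $Q/4\le q\le5Q$ and $|a/q-u|\le C^{-2}$;
- $q$ varies by $O(\Delta Q)$, and $a/q$ varies by at most $16H/Q^2$.

For fixed $a,q,c$, equation (3.5) gives $du\,dy=q^{-1}d\sigma\,dt$. So the set of $g$ with $u\in\mathbb R$, $(c,y)\in\mathcal R$ and $(a,q)\in\bigcup_jgB_j$ has measure at most $\Delta Q/(4q)$. Equality holds when $Q\le q\le2Q$, because then $y=q/t-c\sigma$ automatically lies in $[C,8C]$.

Put $\Psi(a,q)=(q/Q)W(q/Q)S_\alpha(a/q)$ for real $a,q$. We obtain
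$$\Sigma=\frac4\Delta\int_\Omega\sum_j\sum_{x\in\mathcal V\cap gB_j}\Psi(x)F(x)\,dg.$$
Replace $\Psi(x)$ by $\Psi_j(g)=\Psi(g(jZ/J,Z))$. The difference is
$$\ll\Delta|S_\alpha(a/q)|+\int_{|z|\le16H/Q^2}|S_\alpha'(a/q+z)|\,dz.$$
By (2.1) and (3.3), this has $\ell^2$-norm $O(\Delta Q)$ over reduced fractions modulo 1 with $q\le5Q$. By the measure bound and (3.2), the replacement costs $O(\Delta Q^2R^{1/2})$.

Define $f_r$ on $\mathbb P^1(\mathbb Z/r)$ by $f_r(a,q)=e(a\bar q/r)$ if $(q,r)=1$, and $f_r(a,q)=0$ otherwise. Reciprocity gives $e(-a\bar r/q)=e(a\bar q/r)e(-a/(qr))$. So for $x\in\mathcal V\cap gB_j$,
$$F(x)=\sum_r\beta_re(-u/r)f_r(x)+O(C^{-2}).$$
Parseval's identity in $u$ gives $\int_\Omega\sum_j|\Psi_j|^2\,dg\ll JC^2$. By (3.4), the last error term therefore contributes $O(\Delta^{-1}C^{-2}Q^2)=O(\Delta Q^2)$. Cauchy–Schwarz now yields
$$\Sigma\ll\Delta Q^2R^{1/2}+\Delta^{-1}(JC^2)^{1/2}\Big(\sum_{R<r_1,r_2\le2R}|I(r_1,r_2)|\Big)^{1/2}.$$
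Here, with $\xi=1/r_1-1/r_2$ and $\mathcal P(g)=\bigcup_j(\mathcal V\cap gB_j)^2$,
$$I(r_1,r_2)=\int_\Omega e(-\xi u)\sum_{(x_1,x_2)\in\mathcal P(g)}f_{r_1}(x_1)\overline{f_{r_2}(x_2)}\,dg.$$
This is a weighted count of integer matrices of determinant $O(H)$. By (3.3), it suffices to prove
$$\sum_{r_1,r_2}|I(r_1,r_2)|\lesssim D^{1/2}T^{-1/2}C^2YR.\tag{3.6}$$

**Step 2: the diagonal.** Fix $r,c,y,j$. The condition $(a,q)\in gB_j$ says that $u-a/q$ lies in an interval $I_q$ of length $O(H/Q^2)$. The function $u\mapsto e(-u/r)\sum_{x\in\mathcal V\cap gB_j}f_r(x)$ has period 1, and its $m$-th Fourier coefficient is
$$\sum_{\substack{q\le5Q\\D\mid q,\ (q,r)=1}}c_q(mr+1)\int_{I_q}e\big(-(m+1/r)z\big)\,dz.$$
Since $r\ge2$, we have $mr+1\neq0$. By (2.3), the coefficient is $\ll Q\tau(|mr+1|)\min(H/Q^2,1/|m|)$. The squares of these bounds sum to $\lesssim H$. Hence $\sum_rI(r,r)\lesssim RC^2JH\ll T^{-1}C^2YR$, which is acceptable.

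**Step 3: a Poincaré series.** Let $r_1\ne r_2$, $\Gamma=\Gamma_0(D)$ and $\Gamma_\infty=n(\mathbb Z)$. Put $\Phi(g)=e(-\xi u)1_{\mathcal R}(c,y)$. For $\mathbf t=(t_1,t_2)\in\mathbb P^1(\mathbb Z/r_1)\times\mathbb P^1(\mathbb Z/r_2)$ define
$$\Theta(g,\mathbf t)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Phi(\gamma g)f_{r_1}(\gamma t_1)\overline{f_{r_2}(\gamma t_2)}.$$
This is well defined because $f_r(n(1)t)=e(1/r)f_r(t)$. Let $N(g,\mathbf t)$ count the pairs in $\mathcal P(g)$ that reduce to $\mathbf t$. Since $\mathcal P(\gamma g)=\gamma\mathcal P(g)$, folding gives
$$I(r_1,r_2)=\int_{\Gamma\backslash G}\sum_{\mathbf t}N(g,\mathbf t)\Theta(g,\mathbf t)\,dg.\tag{3.7}$$

The sum $\sum_{\mathbf t}N(g,\mathbf t)^2$ counts pairs $(x_1,x_2),(x_1',x_2')\in\mathcal P(g)$ with $r_i\mid\det(x_i,x_i')$ for $i=1,2$. Each determinant is $O(Z^2)$ and vanishes only if $x_i=x_i'$. Sum over $r_1,r_2$, separating the cases in which none, one or both determinants vanish. By (3.4) and the divisor bound, the total is
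$$\lesssim Y^2+RYH+R^2Y\ll Y^2.$$
Since $\Gamma\backslash G$ has volume $\lesssim D$,
$$\sum_{r_1\ne r_2}\int_{\Gamma\backslash G}\sum_{\mathbf t}N(g,\mathbf t)^2\,dg\lesssim DY^2.\tag{3.8}$$
We will show that
$$\sum_{r_1\ne r_2}\int_{\Gamma\backslash G}\sum_{\mathbf t}|\Theta(g,\mathbf t)|^2\,dg\lesssim R^3C^3.\tag{3.9}$$
As $C=RT$, (3.7)–(3.9) and Cauchy–Schwarz then give (3.6).

**Step 4: proof of (3.9).** Put $K_r(\gamma)=\sum_tf_r(\gamma t)\overline{f_r(t)}$, so that $|K_r|\le r$. Unfolding, the integral in (3.9) equals
$$\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}K_{r_1}(\gamma)\overline{K_{r_2}(\gamma)}\int_\Omega\Phi(\gamma g)\overline{\Phi(g)}\,dg.$$
The terms $\gamma=\pm1$ contribute $O(R^2C^2)$. Every other $\gamma$ has the form
$$\gamma=\begin{pmatrix}a&b\\k&d\end{pmatrix}=n(a/k)\,w_k\,n(d/k),\qquad w_k=\begin{pmatrix}0&-1/k\\k&0\end{pmatrix},\quad k\ne0.$$
Grouped into double cosets, these terms contribute $\sum_{D\mid k,\,k\ne0}\mathcal K(k)\mathcal J(k)$, where
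$$\mathcal K(k)=\sum_{\substack{a,d\bmod k\\ad\equiv1}}e\Big(-\xi\frac{a+d}k\Big)K_{r_1}(\gamma)\overline{K_{r_2}(\gamma)},\qquad\mathcal J(k)=\int_G\Phi(w_kg)\overline{\Phi(g)}\,dg.$$
Each summand of $\mathcal K(k)$ is independent of the representatives $a,d$.

The bottom rows of $w_kg$ and $g$ are $k(1/y+uc,uy)$ and $(c,y)$, and their determinant is $k$. If both lie in $\mathcal R$, then $|k|\le8C^2$ and $|u|\le8/|k|$. Thus $\mathcal J(k)\ll C^2/|k|$, and $\mathcal J(k)=0$ for $|k|>8C^2$.

If $(k,r)=1$, the substitution $z=kt+d$ gives $K_r(\gamma)=e((a+d)\bar k/r)S(\bar k,\bar k;r)$. In general write $r=r'r''$ with $(r',k)=1$ and $r''\mid k^\infty$. Factor $K_r$ by the Chinese remainder theorem, and use Weil's bound modulo $r'$ and the trivial bound modulo $r''$. This gives $K_r\lesssim(rr'')^{1/2}$, where $r''\le(k,r)\,r/\operatorname{rad}r$.

Write $|k|=k_0k_1$ with $k_0\mid(r_1r_2)^\infty$ and $(k_1,r_1r_2)=1$. Since $(k,r_1)(k,r_2)\le k_0\cdot(r_1,r_2)$,
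$$K_{r_1}\overline{K_{r_2}}\lesssim R\varrho k_0^{1/2},\qquad\text{where }\varrho^2=(r_1,r_2)\frac{r_1}{\operatorname{rad}r_1}\frac{r_2}{\operatorname{rad}r_2}.$$

There is further cancellation modulo $k_1$. Fix $a,d$ modulo $k_0$, in one of at most $k_0$ ways, and fix lifts of them modulo $k_0r_1r_2$. Choose all representatives $a,d$ in these lifted classes. Then $b=(ad-1)/k$ is fixed modulo $r_1r_2$, so $K_{r_1}\overline{K_{r_2}}$ is constant. The remaining sum is a unimodular constant times $S(n,n;k_1)$, with $n\equiv\pm(r_1-r_2)\overline{k_0r_1r_2}$. Hence
$$\mathcal K(k)\lesssim R\varrho\,k_0^{3/2}k_1^{1/2}(r_1-r_2,k_1)^{1/2}.$$
By Rankin's trick there are $\lesssim1$ possible values $k_0\le8C^2$. As $r_1\ne r_2$,
$$\sum_k|\mathcal K(k)\mathcal J(k)|\lesssim C^2R\varrho\sum_{k_0}k_0^{1/2}(C^2/k_0)^{1/2}\lesssim C^3R\varrho.$$
Finally, $\sum_{r_1,r_2}(r_1,r_2)\lesssim R^2$ and $\sum_{r\le2R}r/\operatorname{rad}r\lesssim R$. So $\sum_{r_1,r_2}\varrho\lesssim R^2$ by Cauchy–Schwarz. Since $R\le C$, this proves (3.9). ∎

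*Proof of Proposition 3.* For all integers $n$,
$$\sum^*_{\chi\bmod q}\chi(n)=\frac1q\sum_{\substack{q=vk\\(v,k)=1}}\mu^2(v)\varphi(k)c_v(n)c_k(n-1).$$
Both sides are multiplicative in $q$, and one checks the identity directly on prime powers. Apply it with $n=mr$ and $(r,q)=1$. After summing over $m$ and $r$, the term of a squarefree $v$ is
$$\frac{\varphi(k)}kE_v(k)=\frac{\varphi(k)}q\sum^*_{a\bmod q}S_\alpha(a/q)\sum_{(r,q)=1}\beta_re(-a\overline{rv}/k).$$
Here $E_v$ is $E$ formed with the admissible coefficients $\alpha_mc_v(m)/v$ and $\beta_r1_{(r,v)=1}$.

Let $V=Q^{\varepsilon/1000}$. The squared absolute values of the inner sum total $O(vQR)$ over $a\bmod q$, and $\varphi(k)/q\le1/v$. By (2.1), the terms $v>V$ contribute $\lesssim V^{-1/2}Q^2R^{1/2}$.

For $v\le V$, insert $\varphi(k)/k=\sum_{b\mid k}\mu(b)/b$. By (3.2), the terms $b>V^2$ contribute $\lesssim V^{-1}Q^2R^{1/2}$. In the rest, insert $1_{(v,k)=1}=\sum_{d\mid(v,k)}\mu(d)$. We are left with sums
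$$\sum_{D\mid k}W\Big(\frac k{Q/v}\Big)E_v(k),\qquad D=\operatorname{lcm}\big(b,d,\ell/(\ell,v)\big)\le V^4,$$
whose coefficients have total size $\lesssim V$. Lemma 4 applies with $Q/v$ and $\varepsilon/2$ in place of $Q$ and $\varepsilon$. It bounds their total by $V^5Q^{2-\varepsilon/160}R^{1/2}\le V^{-1}Q^2R^{1/2}$, up to a factor $\lesssim1$. ∎

## 4. Powers of Gauss sums

Fix $j\ge2$. For a prime $p$ and a non-principal character $\eta$ modulo $p$, define on $\mathbb F_p^\times$
$$h(y)=\frac1{p-1}\sum_{\psi\bmod p}\mathfrak g(\psi)^j\,\overline{\mathfrak g(\psi\eta)}^{\,j}\psi(y).$$

**Lemma 5.** For all complex sequences $a,b,c$ on $\mathbb F_p$,
$$\sum_{u,v\in\mathbb F_p^\times}a_ub_vc_{u-v}h(u/v)\ll_jp^{-1/8}\|a\|\|b\|\|c\|.$$

*Proof.* Opening the Gauss sums gives
$$h(y)=p^{-j}\sum_{\substack{x_i,z_i\in\mathbb F_p^\times\\yx_1\cdots x_j=z_1\cdots z_j}}\bar\eta(z_1\cdots z_j)\,e\Big(\frac{\sum x_i-\sum z_i}p\Big).$$
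This is Katz's hypergeometric sum at $1/y$, for the disjoint $j$-tuples $(1,\dots,1)$ and $(\eta,\dots,\eta)$. Put $H=p^{1/2}h$. By [K, Theorem 8.4.2], $|H|\le j$, and $H$ is up to sign the trace function of a sheaf $\mathcal H$ with these properties:

- It is lisse of rank $j$ and pure of weight 0 on $\mathbb P^1\setminus\{0,1,\infty\}$. It is tame and geometrically irreducible.
- Inertia at $1$ acts by pseudoreflections: some element $\sigma$ has $\operatorname{rank}(\sigma-1)=1$.
- Inertia at each of $0$ and $\infty$ acts by a character times a single unipotent Jordan block.

Normalise $a,b,c$ to have norm 1. By Cauchy–Schwarz in $u-v$, the squared absolute value of our sum is at most
$$\frac1p\sum_s\sum_{u,v\ne0,-s}a_u\overline{a_{u+s}}\,b_v\overline{b_{v+s}}\,H\Big(\frac uv\Big)\overline{H\Big(\frac{u+s}{v+s}\Big)}.$$
The term $s=0$ is $O(1/p)$. For $s\ne0$, rescaling $u,v$ by $s$ turns the kernel into the matrix
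$$\mathcal M(u,v)=H\Big(\frac uv\Big)\overline{H\Big(\frac{u+1}{v+1}\Big)},\qquad u,v\ne0,-1.$$
Since $\sum_{s,u}|a_ua_{u+s}|^2=1$, and likewise for $b$, these terms total at most $\|\mathcal M\|_{\rm op}/p$. We claim that
$$\sum_u\mathcal M(u,v)\overline{\mathcal M(u,v')}\ll_jp^{1/2}\qquad(v\ne v').\tag{4.1}$$
This gives $\|\mathcal M\|_{\rm op}^4\le\operatorname{tr}\big((\mathcal M^*\mathcal M)^2\big)\ll p^3$, and the lemma follows.

To prove (4.1), let $\pi$ be the geometric fundamental group of $\mathbb P^1\setminus\{0,-1,v,v',\infty\}$. Let $V,V'$ be its representations given by $\mathcal H(u/v)$ and $\mathcal H(u/v')$. Apart from $O(1)$ terms, (4.1) is the sum of the trace function of $\mathcal G_0\otimes\mathcal G_1^\vee$, where
$$\mathcal G_0=V\otimes V'^\vee,\qquad\mathcal G_1=\mathcal H\Big(\frac{u+1}{v+1}\Big)\otimes\mathcal H\Big(\frac{u+1}{v'+1}\Big)^\vee.$$

We show that $\mathcal G_0$ is irreducible. Let $\pi_v$ be the normal subgroup generated by inertia at $v$. By Clifford's theorem, $V|_{\pi_v}$ is semisimple and $\pi$ permutes its isotypic components. Some power of a generator of tame inertia at 0 preserves every component. That power is still a single Jordan block, so there is only one component. Its multiplicity divides $\operatorname{rank}(\sigma-1)=1$, so $V|_{\pi_v}$ is irreducible.

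The group $\pi_v$ acts trivially on $V'$. Hence every $\pi$-stable subspace of $V\otimes V'^\vee$ has the form $V\otimes V''$, with $V''\subset V'^\vee$ stable under $\pi$. Since $V'$ is irreducible, so is $\mathcal G_0$.

As $j\ge2$, $\mathcal G_0$ is ramified at $u=0$, whereas $\mathcal G_1$ is lisse there. Therefore $\operatorname{Hom}_\pi(\mathcal G_0,\mathcal G_1)=0$, and $H^2_c$ of $\mathcal G_0\otimes\mathcal G_1^\vee$ vanishes. By tameness, $H_c^1$ has dimension $3j^4$. The trace formula and Deligne's theorem [D] give (4.1). ∎

**Proposition 6.** Let $p$ be prime and $K\le2Q$. Let $\alpha$ be supported on $1\le|a|\le A$ and $\beta$ on $1\le b\le B$, where $AB\le K^2/p$. Then
$$\sum_{\substack{k\le K\\p\nmid k}}\Big|\sum^*_{\chi\bmod pk}\mathfrak g(\chi)^j\alpha[\chi]\beta[\bar\chi]\Big|\lesssim K^2p^{79/80}\|\alpha\|\|\beta\|.$$

*Proof.* We may assume that $\alpha,\beta$ have norm 1 and are supported on integers prime to $p$. Write $\chi=\chi'\psi$, with $\chi'$ primitive modulo $k$ and $\psi$ non-principal modulo $p$. Then $\mathfrak g(\chi)=\chi'(p)\psi(k)\mathfrak g(\chi')\mathfrak g(\psi)$.

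Take absolute values for each $\chi'$. By (2.1) and (2.2), adding the principal $\psi$ costs $\lesssim K^2$. By Cauchy–Schwarz it then suffices to show that
$$\mathcal S:=\sum_k\sum^*_{\chi'\bmod k}\Big|\sum_{\psi\bmod p}\mathfrak g(\psi)^j\psi(k)^j\alpha[\chi'\psi]\beta[\overline{\chi'\psi}]\Big|^2\lesssim K^2p^{2-1/40}.$$

The inner sum is a linear combination of values $\chi'(a\bar b)$ with $(b,k)=1$. Apply (2.2) and expand the square, which produces $1_{(b_1b_2,k)=1}c_k(a_1b_2-a_2b_1)$. Call the two characters modulo $p$ that occur $\psi$ and $\psi\eta$, and remove the coprimality condition by Möbius inversion. With
$$U^{(d)}_n=\sum_{ab=n,\ d\mid b}\alpha_a\overline{\beta_b}\,\eta(b),\qquad V^{(d)}_n=\sum_{ab=n,\ d\mid b}\alpha_a\eta(a)\overline{\beta_b},$$
we obtain
$$\mathcal S\le\sum_{\eta,\psi}\mathfrak g(\psi)^j\overline{\mathfrak g(\psi\eta)}^{\,j}\sum_k\bar\eta(k)^j\sum_{d_1,d_2\mid k}\mu(d_1)\mu(d_2)\sum^*_{x\bmod k}S_{\psi U^{(d_1)}}\Big(\frac xk\Big)\overline{S_{\psi V^{(d_2)}}\Big(\frac xk\Big)}.$$

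The divisor bound gives $\sum_d\|U^{(d)}\|^2\lesssim1$. So for $1\le D\le p$, (2.1) gives
$$\sum_k\sum^*_{x\bmod k}\Big(\sum_{d\mid k,\ d\ge D}|S_{\psi U^{(d)}}(x/k)|\Big)^2\lesssim K^2/D+AB\ll K^2/D,$$
and the same holds for $V$. Thus the principal $\eta$ contributes $\lesssim pK^2$, and the terms with $\max(d_1,d_2)\ge D$ contribute $\lesssim p^2K^2D^{-1/2}$.

Now fix a non-principal $\eta$ and $d_1,d_2<D$, and drop the superscripts. After summing over $\psi$, the contribution is $(p-1)\sum_z\lambda_zP(z)$. Here $z$ runs over reduced fractions modulo 1 with denominator at most $K$, $|\lambda_z|\le1$, and
$$P(z)=\sum_{m,n}U_m\overline{V_n}\,h(m\bar n)\,e((m-n)z).$$
This trigonometric polynomial has degree at most $2AB\le K^2$. Take a Schwartz function $\kappa$ with $\hat\kappa=1$ on $[-1,1]$. Then
$$\sum_z\lambda_zP(z)=\int_0^1\rho(x)P(x)\,dx,\qquad\rho(x)=K^2\sum_z\lambda_z\sum_{l\in\mathbb Z}\kappa\big(K^2(z-x+l)\big).$$
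The points $z$ are $K^{-2}$-spaced, so $\rho\ll K^2$.

Replace $x$ by $x+t/p$ and average over $t\bmod p$. The integral becomes
$$\int_0^1\sum_{u,v\in\mathbb F_p^\times}a_u(x)\overline{b_v(x)}\,c_{u-v}(x)h(u/v)\,dx,$$
where
$$a_u(x)=\sum_{m\equiv u\ (p)}U_me(mx),\quad b_v(x)=\sum_{n\equiv v\ (p)}V_ne(nx),\quad c_s(x)=\frac1p\sum_{t\bmod p}\rho\Big(x+\frac tp\Big)e\Big(\frac{st}p\Big).$$
By Parseval's identity, $\|c(x)\|\ll K^2$, $\int_0^1\|a(x)\|^2dx=\|U\|^2$ and $\int_0^1\|b(x)\|^2dx=\|V\|^2$. So the integral is $\lesssim p^{-1/8}K^2$ by Lemma 5. Altogether
$$\mathcal S\lesssim K^2p^2\big(p^{-1}+D^{-1/2}+D^2p^{-1/8}\big).$$
Take $D=p^{1/20}$. ∎

## 5. A weight on the moduli

Fix a small $\nu>0$. Let $\mathcal P$ be the set of primes in $[Q^{\nu^2},Q^\nu]$, and put
$$\mathcal L=\sum_{p\in\mathcal P}\frac1p=\log\frac1\nu+o(1),\qquad w(q)=\frac1{\mathcal L}\#\{p\in\mathcal P:p\,\|\,q\}.$$
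Then $0\le w\ll_\nu1$. The Turán–Kubilius inequality gives
$$\langle(w-1)^2\rangle\ll\frac1Q\sum_{q\le2Q}(w(q)-1)^2\ll\frac1{\mathcal L},\tag{5.1}$$
with constants independent of $\nu$ once $Q$ is large.

A *smooth sum of length $N\ge1$* is $\mathcal N(\chi)=N^{-1/2}\sum_nV(n/N)\chi(n)$, with $V$ smooth and supported in $[\frac12,2]$. For primitive $\chi$ modulo $q>1$, Poisson summation gives
$$\mathcal N(\chi)=\mathfrak g(\chi)\sum_{b\ne0}\bar\chi(b)(N/q)^{1/2}\hat V(bN/q).\tag{5.2}$$
In particular, $\mathcal N(\chi)\ll N^{-100}$ when $q\le2Q$ and $N\ge Q^{1+\varepsilon}$.

**Corollary 7.** Let $0<\varepsilon<\frac1{20}$, and let $\nu$ be small enough in terms of $\varepsilon$. There is $\delta'>0$ with the following properties.

(a) Let $A,B$ be polynomials of lengths $M,R$ satisfying (3.1), and suppose the coefficient of $B$ at 1 is zero. Then $\langle wAB\rangle\ll Q^{-\delta'}$.

(b) Let $j\in\{2,3\}$. Let $A$ be a polynomial of length $M\le Q^2$, and let $\mathcal N_i$ be smooth sums of lengths $N_i$ with
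$$\frac{MQ^j}{N_1\cdots N_j}\le Q^{2-\varepsilon}.$$
Then $\langle wA\mathcal N_1\cdots\mathcal N_j\rangle\ll Q^{-\delta'}\prod_i\|V_i\|_{C^l}$ for some $l=l(\varepsilon)$.

*Proof.* Detect parity by $\frac12(1\pm\chi(-1))$. Factors $\chi(-1)$ are harmless, because $\alpha$ may be supported on negative integers in both propositions.

For (a), split $B$ dyadically, write $1_{p\|q}=1_{p\mid q}-1_{p^2\mid q}$, and apply Proposition 3. If $2\nu\le\delta$, the total is $\lesssim Q^{\nu-\delta}$.

For (b), apply (5.2) to each $\mathcal N_i$ and truncate at $|b|\le Q^{1+\varepsilon/(2j)}/N_i$, with negligible error. The functions $x\mapsto e^{x/2}\hat V(\pm e^x)$ are Schwartz. So for $b>0$,
$$(N/q)^{1/2}\hat V(\pm bN/q)=b^{-1/2}\int_{\mathbb R}\Phi_\pm(t)(bN/q)^{it}\,dt,\qquad\int|\Phi_\pm|\ll\|V\|_{C^l}.$$
This separates $b$ from $q$. Combine the $j$ dual variables into one, of length $B=Q^{j+\varepsilon/2}/(N_1\cdots N_j)$.

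For each $p\in\mathcal P$ apply Proposition 6 with $K=2Q/p$. Its hypothesis holds if $6\nu\le\varepsilon$, since then $MB\le Q^{2-\varepsilon/2}\le K^2/p$. The total is $\lesssim\sum_{p\in\mathcal P}p^{-81/80}\ll Q^{-\nu^2/80}$. ∎

## 6. Proof of Theorem 1

Fix a small $\varepsilon>0$, and let $\theta_1=\frac34-\varepsilon$ and $\theta_2=\frac12-\varepsilon$. Choose real $P_i\in C_c^\infty(-1,\theta_i)$ with $P_i(0)=1$ and
$$E_i:=\int_0^\infty P_i'(x)^2\,dx\le\frac1{\theta_i}+\varepsilon.$$
Write $L=L(\frac12,\chi)$ and
$$M_i=\sum_m\frac{\mu(m)\chi(m)}{\sqrt m}P_i\Big(\frac{\log m}{\log Q}\Big).$$
Take $\nu$ small enough in terms of $\varepsilon$.

**Lemma 8.** We have $\langle LM_1\rangle=1+o(1)$, $\langle wLM_2\rangle=\langle w\rangle+o(1)$, and
$$\langle wL^2M_1M_2\rangle=\langle w\rangle+o(1).$$

*Proof.* Insert a smooth dyadic partition of unity into the convergent series $\sum\chi(n)n^{-1/2}$. By (5.2), up to a negligible error, $L$ is a sum of $O(\log Q)$ smooth sums of lengths at most $Q^{1+\varepsilon}$. The first two claims follow from (2.4).

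For the third, consider a product $\mathcal N_1\mathcal N_2M_1M_2$. If $N_1N_2>Q^{5/4}$, Corollary 7(b) applies with $j=2$ and $A=M_1M_2$, which has length $Q^{5/4-2\varepsilon}$.

If $N_1N_2\le Q^{5/4}$, then $A=\mathcal N_1\mathcal N_2M_1$ has length at most $4Q^{2-\varepsilon}$. Corollary 7(a), with $\varepsilon/2$ in place of $\varepsilon$, gives a power saving for $\langle wA(M_2-1)\rangle$. By (2.4), $\langle wA\rangle=a_1\langle w\rangle+O(Q^{-\varepsilon/3})$. The coefficients $a_1$ sum to 1 over the partition. ∎

**Lemma 9.** For the even family, $\langle|LM_1|^2\rangle=1+E_1+o(1)$. For either family, $\langle w^2|LM_2|^2\rangle=(1+E_2)\langle w^2\rangle+o(1)$.

*Proof.* Let $\mathfrak a=\frac14$ for even characters and $\mathfrak a=\frac34$ for odd ones. Put $G(z)=\pi^{-z}\Gamma(\mathfrak a+z/2)^2/\Gamma(\mathfrak a)^2$ and $\zeta_q(s)=\zeta(s)\prod_{p\mid q}(1-p^{-s})$. For $M=\sum_{h\le Q^\theta}\lambda_h\chi(h)h^{-1/2}$ with bounded real $\lambda_h$, define
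$$\mathcal T_q(M)=\operatorname*{Res}_{z=0}\ \frac2zG(z)q^z\zeta_q(1+2z)\sum_{(hk,q)=1}\frac{\lambda_h\lambda_k(h,k)^{1+2z}}{(hk)^{1+z}}.$$
Theorem 1 of [CIS], with both shifts zero, states that for the even family and fixed $\theta<1$,
$$\langle|LM|^2\rangle-\langle\mathcal T_q(M)\rangle\lesssim Q^{-(1-\theta)/2}.\tag{6.1}$$
We use this for $M_1$.

For $M_2$ we use the approximate functional equation
$$|L|^2=2\sum_{m,n}\frac{\chi(m)\bar\chi(n)}{\sqrt{mn}}\cdot\frac1{2\pi i}\int_{(1)}G(z)\Big(\frac q{mn}\Big)^z\frac{dz}z.$$
By (2.3), the terms with $hm\ne kn$ contribute $\lesssim Q^{\theta_2-1/2}$ to $\langle w^2|LM_2|^2\rangle$. The terms with $hm=kn$ give the integral of the function whose residue defines $\mathcal T_q$. Moving the contour to $\operatorname{Re}z=-\frac14$ leaves an error $\lesssim Q^{\theta_2/2-1/4}$. Thus
$$\langle w^2|LM_2|^2\rangle=\langle w^2\mathcal T_q(M_2)\rangle+o(1).$$

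It remains to show that $\mathcal T_q(M_i)=1+E_i+o(1)$ uniformly for $Q\le q\le2Q$. This is the usual computation for a smooth Selberg sieve. Write $P_i(x)=\int\tilde P(t)e^{-(1+it)x}dt$ with $\tilde P$ Schwartz, and put $s_l=(1+it_l)/\log Q$ for $l=1,2$. Compute the residue on the circle $|z|=1/(4\log Q)$. The factor $\zeta_q(1+2z)$ and the sum over $h,k$ together give
$$\zeta_q(1+2z)\prod_{p\nmid q}\big(1-p^{-1-z-s_1}-p^{-1-z-s_2}+p^{-1-s_1-s_2}\big).\tag{6.2}$$
This is $O((\log Q)^{O(1)})$, so we may restrict to $|t_l|\le(\log Q)^{1/2}$.

Compare (6.2) with
$$\frac{\zeta(1+2z)\zeta(1+s_1+s_2)}{\zeta(1+z+s_1)\zeta(1+z+s_2)}.$$
With $\varsigma=(\log Q)^{-1/2}$, the ratio has Euler factors $1+O(\varsigma p^{-3/2})$ for $p\nmid q$, and $1+O(\varsigma p^{-1}\log p)$ for $p\mid q$. Since $\sum_{p\mid q}p^{-1}\log p\ll\log\log Q$, expression (6.2) equals
$$(1+o(1))\frac{(z+s_1)(z+s_2)}{2z(s_1+s_2)}.$$
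Also $G(z)q^z=(1+o(1))Q^z$, and
$$\operatorname*{Res}_{z=0}\frac{Q^z(z+s_1)(z+s_2)}{z^2(s_1+s_2)}=1+\frac{(1+it_1)(1+it_2)}{2+it_1+it_2}.$$
Integration against $\tilde P(t_1)\tilde P(t_2)$ gives $P_i(0)^2+\int_0^\infty P_i'^2$. The errors on the circle total $o\big((1+|t_1|)(1+|t_2|)\big)$ and integrate to $o(1)$. ∎

Now put
$$\mathcal F=\theta_1LM_1+\theta_2\,w\,\overline{LM_2}.$$
This vanishes whenever $L$ does, so $\langle1_{L\ne0}\rangle\ge|\langle\mathcal F\rangle|^2/\langle|\mathcal F|^2\rangle$. By Lemmas 8 and 9,
$$\langle\mathcal F\rangle=\theta_1+\theta_2\langle w\rangle+o(1),$$
$$\langle|\mathcal F|^2\rangle=\theta_1^2(1+E_1)+\theta_2^2(1+E_2)\langle w^2\rangle+2\theta_1\theta_2\langle w\rangle+o(1).$$
Let $Q\to\infty$, then $\nu\to0$ using (5.1), and finally $\varepsilon\to0$. We obtain
$$\liminf_{Q\to\infty}\langle1_{L\ne0}\rangle\ge\frac{(5/4)^2}{(5/4)^2+5/4}=\frac59.$$
Letting $W$ approximate $1_{[1,2]}$ and summing over dyadic ranges proves Theorem 1. ∎

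## 7. Proof of Theorem 2

Choose $0<\varepsilon<\frac1{20}$ so that $\hat\phi$ is supported in $|x|\le\frac{16}7-3\varepsilon$. The explicit formula (see [DPR, §2.2]) gives
$$\mathcal D(\chi,\phi)=\hat\phi(0)-\frac1{\log Q}\sum_n\frac{\Lambda(n)(\chi(n)+\bar\chi(n))}{\sqrt n}\hat\phi\Big(\frac{\log n}{\log Q}\Big)+O\Big(\frac1{\log Q}\Big).\tag{7.1}$$
We first prove, without GRH, that for all small enough $\nu$,
$$\langle w\mathcal D(\chi,\phi)\rangle=\hat\phi(0)\langle w\rangle+o(1).\tag{7.2}$$
The family is closed under conjugation, so it suffices to treat $\chi(n)$.

For $n\le Q^{16/7}$, Heath-Brown's identity [IK, Proposition 13.3] reads
$$\Lambda(n)=\sum_{k=1}^5(-1)^{k-1}\binom5k\sum_{\substack{m_1\cdots m_kn_1\cdots n_k=n\\m_i\le Q^{16/35}}}\mu(m_1)\cdots\mu(m_k)\log n_1.$$
Insert smooth dyadic partitions in all variables, and discard the pieces outside the support of $\hat\phi$. Then separate the variables by
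$$\hat\phi\Big(\frac{\log n}{\log Q}\Big)=\int\phi(t)n^{-2\pi it/\log Q}\,dt.$$

We obtain $O((\log Q)^{10})$ integrals of products of at most ten polynomials. The factors are supported on integers $\asymp Q^{\sigma_i}$, where $\sigma_i\ge0$ and $\sigma=\sum\sigma_i\le\frac{16}7-2\varepsilon$. Every factor with $\sigma_i>\frac12$ is a smooth sum, with $\|V\|_{C^l}\ll(1+|t|)^l\log Q$. It suffices to save a power of $Q$ in the $w$-weighted average of each product. There are four cases.

1. If $\sigma\le2-\varepsilon$, use (2.4). The coefficient at 1 vanishes because of the factor $\log n_1$.
2. If some $\sigma_i>1+\varepsilon$, the product is negligible by (5.2).
3. If a subsum $\rho$ of the $\sigma_i$ lies in $[\frac27,\frac47]$, glue those factors into $B$ and the rest into $A$. Since $\sigma-\rho\le2-2\varepsilon$ and $\sigma+3\rho\le4-2\varepsilon$, Corollary 7(a) applies.
4. Otherwise every $\sigma_i\le\frac47$ is less than $\frac27$. Adding these one at a time shows that their sum $s$ is less than $\frac27$. The remaining $j$ factors have $\sigma_i>\frac47$ and are smooth sums. We have $j\le3$ because $\sigma<\frac{16}7$, and $j\ge2$ because cases 1 and 2 fail. Finally
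$$s+j-(\sigma-s)<\tfrac47+3-(2-\varepsilon)<2-2\varepsilon,$$
so Corollary 7(b) applies.

This proves (7.2).

Now assume GRH. Choose an even Schwartz function $\phi_0\ge|\phi|$ with $\hat\phi_0$ supported in $[-1,1]$. For example, convolve $\sup_{|y-x|\le1}|\phi(y)|$ with a non-negative even Schwartz function that is at least 1 on $[-1,1]$ and has Fourier support in $[-1,1]$.

All $\gamma$ are real, so $|\mathcal D(\chi,\phi)|\le\mathcal D(\chi,\phi_0)$. By (7.1), (2.4) and (5.1),
$$|\langle(w-1)\mathcal D(\chi,\phi)\rangle|\le\langle|w-1|\mathcal D(\chi,\phi_0)\rangle=\hat\phi_0(0)\langle|w-1|\rangle+o(1)\ll\mathcal L^{-1/2}.$$
Letting $Q\to\infty$ and then $\nu\to0$ in (7.2) gives $\langle\mathcal D(\chi,\phi)\rangle\to\hat\phi(0)$.

Finally take $\phi=\hat f^{\,2}$, where $f\in C_c^\infty(-\frac87,\frac87)$ is real and even, has integral 1, and approximates $\frac7{16}1_{[-8/7,8/7]}$ in $L^2$. Then $1_{L(1/2,\chi)=0}\le\mathcal D(\chi,\phi)$, and $\hat\phi(0)=\int f^2$ is arbitrarily close to $\frac7{16}$. Removing $W$ as before gives the proportion $\frac9{16}$. ∎
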